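\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[margin=3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{quest}[thm]{Question}
\numberwithin{equation}{section}
\DeclareMathOperator{\df}{def}
\newcommand{\A}{\mathbf A}
\newcommand{\PP}{\mathbf P}
\newcommand{\Fq}{\mathbf F_q}
\newcommand{\OO}{\mathscr O}
\newcommand{\EE}{\mathscr E}
\newcommand{\FF}{\mathscr F}
\newcommand{\KK}{\mathscr K}
\newcommand{\TT}{\mathscr T}

\begin{document}

\begin{center}
\textbf{\Large\textsc{Purity of strong approximation for complete intersections over global function fields}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
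Let $X\subset\PP^n$ be a smooth complete intersection of multidegree $(d_1,\dots,d_c)$ over a global field of characteristic at least $\max d_i$, whose constant field is large in terms of $n$ only. If $150\sum d_i^2\le n$, the complement of every closed subset of codimension $2$ of $X$ satisfies strong approximation. A similar statement holds for affine complete intersections. The proof establishes weak approximation for the rational curves through a general rational point of $X$.
\end{abstract}

\renewcommand{\abstractname}{R\'esum\'e}
\begin{abstract}
Soit $X\subset\PP^n$ une intersection compl\`ete lisse de multidegr\'e $(d_1,\dots,d_c)$ sur un corps global de caract\'eristique au moins $\max d_i$, dont le corps des constantes est assez grand en fonction de $n$. Si $150\sum d_i^2\le n$, tout ouvert de $X$ contenant les points de codimension $1$ v\'erifie l'approximation forte. Un \'enonc\'e analogue vaut dans le cas affine.
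\end{abstract}

\section{Introduction}

Deleting a closed subset of codimension at least $2$ from a smooth variety changes neither its fundamental group nor its Brauer group. It does change its integral points, because a point may meet the deleted subset modulo a prime. Wittenberg \cite[Question~2.11]{Wit} asked whether strong approximation detects the difference.

\begin{quest}\label{quest}
Let $X$ be a smooth variety over a number field which satisfies strong approximation off a finite set of places $S$. Is the same true of the complement of every closed subset of codimension at least $2$?
\end{quest}

The first positive answers concerned varieties with a large group action: affine spaces, by Cao--Xu \cite{CX} and Wei \cite{Wei}, then many simply connected groups, by Cao--Liang--Xu \cite{CLX} and Cao--Huang \cite{CH}. Recently Zhang \cite{Zha} treated smooth complete intersections of large dimension by joining rational points with conics. His proof rests on Birch-type theorems, which require a number of variables exponential in the degrees.

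Over the function field of a complex curve, a quadratic number of variables is enough. Building on de Jong--Starr \cite{dJS} and Chen--Zhu \cite{CZ}, Boughattas \cite[Th\'eor\`eme~1.7]{Bou} answered the analogous question for the complement of a smooth hyperplane section in a smooth complete intersection of $\PP^n$ with $\sum d_i^2\le n$. The rational curves that he needs are supplied by the theorem of Graber, Harris and Starr, which is not available over a global field.

\medskip

In this text $K$ is a global field of characteristic $p>0$, with field of constants $\Fq$. We write $\A_K^S$ for its ring of ad\`eles off $S$.

\begin{defi}
A $K$-variety $U$ satisfies \emph{strong approximation off $S$} if $U(K)$ is dense in $U(\A_K^S)$. It satisfies \emph{purity of strong approximation off $S$} if $U\setminus Z$ satisfies strong approximation off $S$ for every closed subset $Z$ of codimension at least $2$.
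\end{defi}

Rational points of complete intersections over such fields have been studied with the circle method by Lee \cite{Lee} and Browning--Vishe--Yamagishi \cite{BVY}, again in exponentially many variables, and geometrically by Tian \cite{Tia} in small degree. Hase-Liu \cite{HL} has shown that quadratically many variables suffice in Birch's theorem for smooth hypersurfaces over $\Fq(t)$, when $p$ exceeds the degree and $q$ is large. Such counts do not yield purity. One must discard the points that meet $Z$ modulo a prime of large degree, and geometric bounds for their number are useful only when $q$ is large in terms of the degree of $Z$. Purity concerns all $Z$ over one fixed field.

We show that purity nevertheless holds in a quadratic range. Our first result is projective.

\begin{thm}\label{thproj}
For every $n$ there is an integer $q_0(n)$ with the following property. Suppose that $q\ge q_0(n)$, and let $X\subset\PP^n_K$ be a smooth complete intersection of multidegree $(d_1,\dots,d_c)$ such that
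\[
2\le d_i\le p\qquad\text{and}\qquad 150\sum_{i=1}^c d_i^2\le n .
\]
Then $X(K)\neq\emptyset$, and $X$ satisfies purity of strong approximation off the empty set.
\end{thm}

The bound $q_0(n)$ is independent of the deleted subset, of the coefficients of $X$ and of the genus of $K$. In particular, for given $n$, the theorem applies to every global field of large enough characteristic.

The second result is a counterpart over global fields of the theorem of Boughattas. Let $D$ be a smooth hyperplane section of $X$. Choose equations for $X$, in coordinates in which $D$ is given by $x_0=0$. A place is \emph{good} if these equations are integral there and reduce to those of a smooth complete intersection whose section by $x_0=0$ is smooth.

\begin{thm}\label{thaff}
Under the hypotheses of Theorem~\ref{thproj}, let $S$ be a non-empty finite set of places. Suppose that all places outside $S$ are good, or that $\sum d_i^3\le n$. Then $X\setminus D$ satisfies purity of strong approximation off $S$.
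\end{thm}

Both results come from the construction of many rational curves defined over $K$.

\begin{thm}\label{thcurves}
Under the hypotheses of Theorem~\ref{thproj}, there are an integer $e\geq1$, depending only on $n$, and a dense open subset $X^\circ\subset X$ with the following property. For every $y\in X^\circ(K)$, the variety of free morphisms $f:\PP^1\to X$ of degree $e$ with $f(0)=y$ has a $K$-point and satisfies weak approximation.
\end{thm}

Since $K(u)$ is a $C_3$ field, arguments of Tsen--Lang type give rational curves over $K$ only when $n$ has the order of $\sum d_i^3$. The quadratic order is the natural one for Theorem~\ref{thcurves}, as the expected dimension of the space of curves of degree $e$ and height $N$ grows like $(n+1-\sum d_i^2)eN$. We have not tried to optimize the constant $150$. Our method does not reach small constant fields, and we do not know whether the additional hypothesis of Theorem~\ref{thaff} can be dropped.

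\medskip

Section~2 introduces \emph{flexible} systems of forms, defined by a dimension bound on their chains of lines, and transfers this bound to solutions on a curve by a degeneration. Breaking rational curves into lines is a classical device (see \cite{HRS,dJS}), and a weighted degeneration is also used in \cite{HL}.

Section~3 proves an approximation theorem for flexible systems by the circle method. Controlling minor arcs through singular loci is an idea of Sawin \cite{Saw}, pursued in \cite{HL}. Here the frequency is allowed to move in a linear space, which confines the singularities to a locus controlled by Section~2. Unequal degrees are treated one after another, as in Browning--Heath-Brown \cite{BHB}.

Section~4 shows that the equations of the curves of any degree through a general point of $X$ are flexible. This is the key point, for the number of these equations grows with the degree of the curve, while the condition on $n$ does not. (The circle method was applied to rational surfaces, in exponentially many variables, by Browning--Yamagishi \cite{BY}.) Local curves are then built with Koll\'ar's combs with conjugate teeth \cite{Kol99}. The last step, from curves to strong approximation, follows \cite{CZ} and \cite[Proposition~4.11]{Bou}; compare \cite{Zha}.

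\subsection*{Notations}

We write $K=\Fq(\Gamma)$, with $\Gamma$ a smooth projective curve of genus $g$. For a place $v$, the completion $K_v$ has ring of integers $\OO_v$, uniformizer $\pi_v$ and residue field $k_v$ of cardinality $q_v$. Forms of degrees $\delta_1,\dots,\delta_R$ in more than $\sum\delta_a^2$ variables have a non-trivial common zero over $K_v$, by the Chevalley--Warning theorem and compactness. We call this the \emph{$C_2$ property}.

The \emph{corank} of a linear map is the dimension of its cokernel. A common zero of $R$ polynomials is \emph{nonsingular} if their Jacobian matrix has rank $R$ there. The coefficient of $t^m$ in $h$ is written $[t^m]h$. Given polynomials $G_a$ of degree at most $\delta_a$, we write $G_a^+$ for their homogeneous parts of degree $\delta_a$, and call them the \emph{leading forms}.

\section{Flexible systems of forms}

In this section $k$ is an algebraically closed field.

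\subsection{Chains of lines}

Let $G=(G_1,\dots,G_R)$ be forms on $k^M$ of degrees $\delta_1,\dots,\delta_R\ge1$. Let $N\ge0$ be even, and let $\xi=(\xi_0,\dots,\xi_N)$ with $\xi_i\in k^M$. For $0\le m\le\delta_aN$ put
\[
G_{a,m}(\xi)=[t^m]\,G_a(\xi_it^i+\xi_{i+1}t^{i+1}),\qquad i=\lfloor m/\delta_a\rfloor .
\]
In particular $G_{a,\delta_ai}(\xi)=G_a(\xi_i)$. These \emph{chain equations} express that $G$ vanishes on the span of any two consecutive vectors.

We partition them into sets $\mathscr C_0,\dots,\mathscr C_N$. For $i$ even, $\mathscr C_i$ consists of the $G_{a,\delta_ai}$, which involve only $\xi_i$. For $i$ odd, $\mathscr C_i$ consists of the $G_{a,m}$ with $|m-\delta_ai|<\delta_a$, which involve only $\xi_{i-1},\xi_i,\xi_{i+1}$. The \emph{defect} of $\xi$ is
\[
\df(\xi)=\sum_{i=0}^N\operatorname{corank}\bigl(\partial\mathscr C_i/\partial\xi_i\bigr).
\]
If the even indices are listed first, the Jacobian matrix of the chain equations is block triangular. Hence the Jacobian matrix of any set of chain equations has corank at most $\df(\xi)$.

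\begin{defi}
The system $G$ is \emph{flexible} if, for every even $N$, every set $\mathscr I$ of chain equations and every $r\ge0$, the locus where the equations of $\mathscr I$ vanish and $\df(\xi)\ge r$ has codimension at least $|\mathscr I|+10r$ in $(k^M)^{N+1}$.
\end{defi}

A subsystem of a flexible system is flexible.

\subsection{A degeneration lemma}

Let now $G_a\in k[[z]][x_1,\dots,x_M]$ have degree at most $\delta_a$, and put $\Phi_a(\lambda,x)=\lambda^{\delta_a}G_a(x/\lambda)$, so that $\Phi_a(0,x)=G_a^+(x)$. Assume that the reduction $\overline G$ of $G^+$ modulo $z$ is flexible.

Let $s_0,\dots,s_N\in k[[z]]$ satisfy $s_i=z^i+O(z^{i+1})$. Put $w(i)=(N+1-i)^2$ for integers $i$, and extend $w$ affinely between consecutive integers. With a new variable $\tau$, set
\[
x_\tau=\sum_{i=0}^N\tau^{w(i)}\xi_is_i .
\]
A monomial in $\xi_{i_1},\dots,\xi_{i_{\delta_a}}$ occurs in $[z^m]G_a^+(x_\tau)$ only if $\sum i_j\le m$. The sequence $w(i)$ is strictly decreasing and strictly convex. So for $m\le\delta_aN$, the exponent of $\tau$ is smallest exactly when $\sum i_j=m$ and the $i_j$ differ by at most $1$. This gives
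\begin{equation}\label{init}
[z^m]\,G_a^+(x_\tau)=\tau^{\delta_aw(m/\delta_a)}\bigl(\overline G_{a,m}(\xi)+O(\tau)\bigr)\qquad(0\le m\le\delta_aN).
\end{equation}
Moreover $j\mapsto w(j)+2(N+1-i)j$ attains its minimum $\mu_i$ only at $j=i$, whence
\begin{equation}\label{eval}
x_\tau\big|_{z=\tau^{2(N+1-i)}}=\tau^{\mu_i}\bigl(\xi_i+O(\tau)\bigr).
\end{equation}
Let $\mathscr S$ be a closed cone in $\bigoplus_ik^Ms_i$. The condition $x_\tau\in\mathscr S$ defines a cone over $k((\tau))$ in the variables $\xi$. The special fibre of its closure over $k[[\tau]]$ is a cone of dimension $\dim\mathscr S$, which we call the \emph{limit} of $\mathscr S$.

\begin{lem}\label{jets}
Let $m\ge1$, $0\le m_a\le m$, $r\ge0$ and $\lambda\in k$. Consider the $x\in(k[z]/z^m)^M$ such that $\Phi_a(\lambda,x)\equiv0\bmod z^{m_a}$ for all $a$, and such that the $k$-linear map
\[
\partial\Phi/\partial x:(k[z]/z^m)^M\to(k[z]/z^m)^R
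\]
has corank at least $r$. They form a closed subset of codimension at least $\sum m_a+10r$.
\end{lem}

\begin{proof}
The pairs $(\lambda,x)$ in question form a closed cone, so it suffices to treat $\lambda=0$. Take $N\ge m$ and $s_i=z^i$, and pull the set back to $\bigoplus k^Ms_i$. By \eqref{init}, on its limit the $\overline G_{a,j}$ with $j<m_a$ vanish, and the Jacobian matrix of the $\overline G_{a,j}$ with $j<m$ has corank at least $r$. Thus $\df\ge r$ on the limit, and flexibility applies.
\end{proof}

\subsection{Solutions on a curve}\label{curve}

Let $\Gamma$ be a smooth projective curve of genus $g$ over $k$. Let $L$ and $\Delta$ be divisors, with $\deg L\ge2g$ and $\Delta\geq0$. Let $N$ be the largest even integer at most $\deg L-2g$, and put
\[
\EE=\OO(L)^M,\quad \FF_a=\OO(\delta_aL+\Delta),\quad \FF=\bigoplus_a\FF_a,\quad E=H^0(\EE),\quad A_a=H^0(\FF_a)^\vee .
\]
Let $G_a\in k(\Gamma)[x_1,\dots,x_M]$ have degree at most $\delta_a$. We make two assumptions: $G_a$ has regular coefficients in local trivializations of $\OO(L)$ and $\FF_a$, and $G^+$ has flexible reduction at some point $b$ outside the supports of $L$ and $\Delta$.

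The homogenizations define polynomial maps $\Phi_a:k\oplus E\to H^0(\FF_a)$. At each $(\lambda,x)\in k\oplus E$ we have a map of sheaves $J=\partial\Phi/\partial x:\EE\to\FF$. Let $\rho(\lambda,x)$ be the larger of the following two numbers:
\begin{itemize}
\item the corank of $J:H^0(\EE)\to H^0(\FF)$;
\item the least corank of $J:H^0(\EE(-\Xi))\to H^0(\FF(-\Xi))$, where $\Xi$ runs over the reduced effective divisors of degree $N/2+1$.
\end{itemize}
The function $\rho$ is upper semicontinuous. It is invariant under scaling of $(\lambda,x)$ and under extension of $k$.

\begin{prop}\label{global}
Let $\Lambda_a\subset A_a$ be linear subspaces and let $r\ge0$. The cone of the $(\lambda,x)$ such that $\Lambda_a$ annihilates $\Phi_a(\lambda,x)$ for all $a$, and $\rho(\lambda,x)\ge r$, has dimension at most
\[
\dim E-\sum_a\dim\Lambda_a-10r+O(1),
\]
where the implied constant depends only on $M$, $(\delta_a)$, $g$ and $\deg\Delta$.
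\end{prop}

\begin{proof}
Let $z$ be a local parameter at $b$. By Riemann--Roch there are sections $s_0,\dots,s_N$ of $\OO(L)$ with $s_i=z^i+O(z^{i+1})$. The subspace $\{0\}\oplus\bigoplus k^Ms_i$ has codimension $O(1)$ in $k\oplus E$, so it suffices to bound the dimension of its intersection $\mathscr S$ with our cone.

The functionals $[z^m]$ with $m\le\delta_aN$ are independent and span a subspace of codimension $O(1)$ in $A_a$. We may assume that it contains $\Lambda_a$. For each non-zero element of $\Lambda_a$, consider the largest $m$ that occurs in it. This yields $\dim\Lambda_a$ distinct integers $m$. Since $w$ is strictly decreasing, \eqref{init} shows that the corresponding $\overline G_{a,m}$ vanish on the limit of $\mathscr S$. It remains to prove that $\df\ge r-O(1)$ on this limit.

The cone $\mathscr S$ is the union of two closed cones, according to which of the two numbers defining $\rho$ is at least $r$. On the first, the Jacobian matrix of the functions \eqref{init} has corank at least $r-O(1)$. This persists at $\tau=0$, as required.

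On the second, take for $\Xi$ the divisor over $k((\tau))$ formed by the points $z=\tau^{2(N+1-i)}$ with $0\leq i\leq N$ even. The restriction maps from $H^0(\EE)$ and $H^0(\FF)$ to $\Xi$ are onto. Therefore the map
\[
E\to H^0(\FF)\oplus\EE|_\Xi,\qquad\zeta\mapsto(J\zeta,\zeta|_\Xi)
\]
has corank at least $r+R\deg\Xi$. Restrict it to $\bigoplus k^Ms_i$, and keep only the coordinates $[z^m]$, $m\le\delta_aN$, on $H^0(\FF_a)$. The corank drops by $O(1)$ at most. By \eqref{init} and \eqref{eval}, after rescaling rows and columns this map specializes at $\tau=0$ to
\[
\zeta\mapsto\bigl((d_\xi\overline G_{a,m}(\zeta))_{a,m},\ (\zeta_i)_{i\text{ even}}\bigr).
\]
The corank of the latter is $R\deg\Xi+\sum_{i\text{ odd}}\operatorname{corank}(\partial\mathscr C_i/\partial\xi_i)$. Hence $\df(\xi)\ge r-O(1)$.
\end{proof}

The second number in the definition of $\rho$ is there for the following reason.

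\begin{lem}\label{small}
Let $\Theta$ be an effective divisor with $\rho(\lambda,x)+\deg\Theta+g<N/2$. Then $\TT=\operatorname{coker}J$ is a torsion sheaf of length at most $\rho(\lambda,x)$, and $\KK=\ker J$ satisfies $H^1(\KK(-\Theta))=0$. Consequently there is an effective divisor $\Theta'$ of degree at most $\rho(\lambda,x)$ such that
\[
J\bigl(H^0(\EE(-\Theta))\bigr)\supset H^0(\FF(-\Theta-\Theta')).
\]
\end{lem}

\begin{proof}
Choose $\Xi$ with least corank. Since $H^1(\EE(-\Xi))=0$, this corank is equal to $h^0(\TT(-\Xi))+h^1(\KK(-\Xi))$.

If $\TT$ had positive rank, some $\FF_a$ would inject into it, and then $h^0(\TT(-\Xi))\ge N/2$. So $\TT$ is torsion of length at most $\rho$.

If $H^1(\KK(-\Theta))\ne0$, Serre duality gives a non-zero map $\KK\to\omega_\Gamma(\Theta)$. Then
\[
h^1(\KK(-\Xi))=\dim\operatorname{Hom}(\KK,\omega_\Gamma(\Xi))\ge h^0(\OO(\Xi-\Theta))>N/2-\deg\Theta-g>\rho,
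\]
a contradiction. Hence $H^0(\EE(-\Theta))$ maps onto $H^0((\operatorname{im}J)(-\Theta))$, and we take for $\Theta'$ the divisor of $\TT$.
\end{proof}

\section{A circle method for flexible systems}

This section is devoted to the proof of the following theorem. Flexibility over a finite field means flexibility over its algebraic closure.

\begin{thm}\label{circle}
Given $M$ and $\delta_1,\dots,\delta_R$, the following holds whenever $q$ is large in terms of these integers. Let $G_a\in K[x_1,\dots,x_M]$ have degree at most $\delta_a$, and assume that $G^+$ has flexible reduction at almost all places. Let $\infty$ be a place, and let $\Omega_v\subset K_v^M$ be open subsets, equal to $\OO_v^M$ for almost all $v$, such that:
\begin{enumerate}[label=(\roman*)]
\item for $v\ne\infty$, the set $\Omega_v$ contains a nonsingular zero of $G$;
\item the set $\Omega_\infty$ contains a nonsingular zero of $G^+$.
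\end{enumerate}
Then, for every large integer $\nu$, there is a zero $x\in K^M$ of $G$ with $x\in\Omega_v$ for all $v\ne\infty$ and $\pi_\infty^\nu x\in\Omega_\infty$.
\end{thm}

Throughout the section, the letter $C$ denotes constants that depend only on $M$ and $(\delta_a)$. Constants implied by $O(\cdot)$ and $\ll$ may depend on all the data, but not on $\nu$.

\subsection{Counting points on cones}

Write $b(I)$ for the sum of the compactly supported $\ell$-adic Betti numbers of $I\otimes\overline{\mathbf F}_q$, where $\ell\neq p$. Katz \cite{Kat} proved that $b(I)\le6\cdot2^r(r\delta+3)^{m+1}$ if $I\subset\A^m$ is defined by $r$ equations of degree at most $\delta$. The next lemma is a relative form of the estimate of Hooley and Katz \cite{Hoo}.

\begin{lem}\label{cones}
Let $P$ be a smooth equidimensional $\Fq$-variety. Let $I\subset\A^m\times P$ be defined by $r$ equations, homogeneous of positive degree for some positive weights on $\A^m$. Put $d=m+\dim P-r$. Assume that the locus $\Sigma\subset I$ where their Jacobian matrix has rank less than $r$ has dimension at most $d-\kappa$, with $\kappa\ge1$. Then
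\[
\bigl|\#I(\Fq)-q^{m-r}\#P(\Fq)\bigr|\le\bigl(b(I)+b(P)\bigr)\,q^{d-(\kappa-1)/2}.
\]
\end{lem}

\begin{proof}
Take cohomology over $\overline{\mathbf F}_q$, with coefficients in $\mathbf Q_\ell$. Weighted scaling contracts $I$ onto $P$, so $H^i(I)=H^i(P)$. The scheme $I$ is a local complete intersection of dimension $d$, so $\mathbf Q_\ell[d]$ is perverse on it \cite[Lemma~III.6.5]{KW}. Hence $H^i_\Sigma(I)=0$ for $i<\kappa$, and $H^i(I\setminus\Sigma)=H^i(P)$ for $i<\kappa-1$. For these $i$, Poincar\'e duality on $I\setminus\Sigma$ and on $P$ gives
\[
H_c^{2d-i}(I)=H_c^{2d-i}(I\setminus\Sigma)\simeq H_c^{2\dim P-i}(P)(r-m).
\]
For the other $i$, the two outer groups have weights at most $2d-\kappa+1$ by \cite{Del}. The trace formula concludes the proof.
\end{proof}

\subsection{The dissection}

Choose a finite set $T$ of places containing $\infty$, outside of which $\Omega_v=\OO_v^M$, the $G_a$ are integral and $G^+$ has flexible reduction. For $v\in T$, shrink $\Omega_v$ to a ball $x_v+\pi_v^{n_v}\OO_v^M$ around the given zero. Then replace $\Omega_\infty$ by $\pi_\infty^{-\nu}\Omega_\infty$.

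If the $n_v$ are large, and then $\nu$ is large, Hensel's lemma shows the following for every $v\in T$:
\begin{equation}\label{lattice}
G\text{ maps the uniform measure on }\Omega_v\text{ to the uniform measure on a lattice of }K_v^R .
\end{equation}
At $\infty$ we apply it to the polynomials $\pi_\infty^{\delta_a\nu}G_a(\pi_\infty^{-\nu}x)$, which tend to $G_a^+$. The lattice at $\infty$ becomes independent of $\nu$ once its $a$-th coordinate is multiplied by $\pi_\infty^{\delta_a\nu}$.

Put $L=\nu\infty-\sum_{v\in T}n_vv$, and use the notation of \S\ref{curve}. For large $\nu$, the set $\mathscr B=K^M\cap\prod_v\Omega_v$ is a coset of $E(\Fq)$. There is an effective divisor $\Delta$, supported on $T$ and independent of $\nu$, such that the polynomials $G_a(x^0+x)$ satisfy the assumptions of \S\ref{curve} for every $x^0\in\mathscr B$.

Let $\psi$ be a non-trivial additive character of $\Fq$. For $\alpha\in\prod_aA_a(\Fq)$ put
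\[
\mathfrak s(\alpha)=\frac1{\#\mathscr B}\sum_{x\in\mathscr B}\psi\Bigl(\sum_a\alpha_a(G_a(x))\Bigr).
\]
The number of zeros of $G$ in $\mathscr B$ is a positive multiple of $\sum_\alpha\mathfrak s(\alpha)$. We shall prove that this sum has a positive limit as $\nu\to\infty$.

Order the equations so that $\delta_1\ge\dots\ge\delta_R$. Put $\varepsilon=1/(8M+56)$ and $Q_a=\lfloor\varepsilon^{R+1-a}N\rfloor$. An element of $A_a(\overline{\mathbf F}_q)$ is \emph{major} if it annihilates $H^0(\FF_a(-\Theta))$ for some effective divisor $\Theta$ of degree at most $Q_a$. By Riemann--Roch, the set of such $\Theta$ is stable under greatest common divisors. Its least element is the \emph{denominator}; it is defined over $\Fq$ if the functional is. We call $\alpha$ major if all its components are.

\subsection{Major arcs}

The functionals with denominator at most $\Theta$ are the functionals on $\FF_a|_\Theta$. Moreover $\mathscr B$ is equidistributed modulo any effective divisor of degree at most $\sum Q_a$. So the Chinese remainder theorem gives
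\begin{equation}\label{major}
\sum_{\alpha\text{ major}}\mathfrak s(\alpha)=\sum_{\deg\Theta_a\le Q_a}\ \prod_v\mathfrak a_v\bigl(v(\Theta_1),\dots,v(\Theta_R)\bigr).
\end{equation}
Here $\mathfrak a_v(m_1,\dots,m_R)$ is the mean over $x\in\Omega_v$ of $\sum_\chi\chi(G(x))$, where $\chi=(\chi_a)$ runs over the characters of $\FF\otimes\OO_v$ with $\chi_a$ of conductor $\pi_v^{m_a}$. In particular $\mathfrak a_v(0)=1$.

For $v\in T$, \eqref{lattice} shows that the $\mathfrak a_v(\mathbf m)$ are non-negative, independent of $\nu$, and zero for all but finitely many $\mathbf m$.

Let $v\notin T$ and $m=\max m_a\ge1$. Then
\begin{equation}\label{local}
\mathfrak a_v(\mathbf m)=\int_{\OO_v^M}\prod_{a:\,m_a\ge1}\Bigl(q_v^{m_a}\mathbf 1_{v(G_a(x))\ge m_a}-q_v^{m_a-1}\mathbf 1_{v(G_a(x))\ge m_a-1}\Bigr)dx .
\end{equation}

Suppose first that $m=1$. By Lemma~\ref{jets}, we may apply Lemma~\ref{cones}, with $P$ a point and $\kappa=10$, to the reduction of any subsystem of the homogenized $G_a$, and also to its section by $\lambda=0$. So each term obtained by expanding \eqref{local} is $\pm1$, up to an error of at most $Cq_v^{-9/2}$. The main terms cancel, and $|\mathfrak a_v(\mathbf m)|\le Cq_v^{-9/2}$.

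Suppose now that $m\ge2$, and put $h=\lfloor m/2\rfloor$. Modulo $\pi_v^m$, the map $G$ is affine on each residue class modulo $\pi_v^{m-h}$. If some $R\times R$ minor of its Jacobian matrix has valuation less than $h$ on this class, the image of the class is stable under translation by $\pi_v^{m-1}\OO_v^R$. Such a class therefore contributes zero.

On the remaining classes all the minors vanish modulo $\pi_v^h$, so the Jacobian map modulo $\pi_v^m$ has corank at least $h$ over the residue field. By Lemma~\ref{jets}, the locus where in addition $v(G_a(x))\ge m_a'$ for all $a$ has codimension at least $\sum m_a'+10h$. It is defined by equations of degree at most $C$ in $Mm$ variables. By B\'ezout's inequality, its number of $k_v$-points is at most $C^m$ times $q_v$ to the power of its dimension. Expanding \eqref{local}, we get $|\mathfrak a_v(\mathbf m)|\le C^mq_v^{-10h}$.

If $q$ is large in terms of $C$, these bounds give $\sum_v\sum_{\mathbf m\ne0}|\mathfrak a_v(\mathbf m)|<\infty$. Hence \eqref{major} tends to the absolutely convergent product $\prod_v\sum_{\mathbf m}\mathfrak a_v(\mathbf m)$. Its factors at $v\in T$ are at least $1$. Its factor at $v\notin T$ is
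\[
\lim_{m\to\infty}q_v^{Rm}\operatorname{vol}\{x\in\OO_v^M:G(x)\equiv0\bmod\pi_v^m\},
\]
which is positive by (i) and Hensel's lemma. So \eqref{major} has a positive limit.

\subsection{Minor arcs}

Fix $a$, and consider the $\alpha$ such that $\alpha_1,\dots,\alpha_{a-1}$ are major and $\alpha_a$ is not. Put $Q=Q_a$ and $Q'=Q_1+\dots+Q_{a-1}$, so that $Q'\le2\varepsilon Q+O(1)$.

We first cut the set of these $\alpha_a$ into nearly linear pieces. Choose effective $\Fq$-divisors $\Xi_1,\Xi_2$ with disjoint supports such that $2Q+2g\le\deg\FF_a(-\Xi_i)\le2Q+O(1)$. The space
\[
B=H^0(\FF_a(-\Xi_1))+H^0(\FF_a(-\Xi_2))
\]
has dimension at most $4Q+O(1)$. It maps onto $\FF_a|_\Theta$ for every effective divisor $\Theta$ over $\overline{\mathbf F}_q$ of degree at most $2Q$. Thus the restriction map $\beta:A_a\to B^\vee$ is injective on major elements.

Let $\Lambda$ be either $\ker\beta$ or the inverse image of an $\Fq$-line of $B^\vee$. The major elements of $\Lambda$ form an $\Fq$-subspace of dimension at most $1$. Let $P$ be obtained from $\Lambda$ by removing this subspace, and also $\ker\beta$ in the second case. No geometric point of $P$ is major. The sets $P(\Fq)$, of which there are $O(q^{4Q})$, partition the non-major elements of $A_a(\Fq)$.

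Fix one piece $P$. Fix also $\alpha_1,\dots,\alpha_{a-1}$, for which there are $O(q^{2Q'})$ choices, and let $\Theta$ be the sum of their denominators. Then $E'=H^0(\EE(-\Theta))$ has codimension at most $MQ'$ in $E$, and the first $a-1$ phases are constant on each coset $x^0+E'(\Fq)$ in $\mathscr B$. Fix such a coset. Let $\Phi_j$ be the homogenization of $G_j(x^0+x)$, and put
\[
\Psi(\lambda,x,\alpha)=\sum_{j\ge a}\alpha_j(\Phi_j(\lambda,x))\qquad\text{on}\qquad\A^1\times E'\times P\times\prod_{j>a}A_j .
\]
We must estimate $\sum_{x,\alpha}\psi(\Psi(1,x,\alpha))$. Write $\mu=\dim\Lambda+\sum_{j>a}\dim A_j$.

\medskip
\emph{The critical locus.} Let $\Sigma$ be the locus where the derivatives of $\Psi$ in $x$ and in $\alpha$ vanish. At a point of $\Sigma$, the space $\Lambda$ annihilates $\Phi_a(\lambda,x)$, we have $\Phi_j(\lambda,x)=0$ for $j>a$, and $(0,\dots,0,\alpha_a,\dots,\alpha_R)$ annihilates $J(E')$. Since $\alpha_a$ is not major, Lemma~\ref{small} forces $\rho(\lambda,x)>Q-Q'$. When $\rho(\lambda,x)=r$, the possible $\alpha$ lie in a space of dimension at most $r+MQ'$. Proposition~\ref{global} now gives
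\begin{equation}\label{crit}
\dim\Sigma\le\dim E'-\mu-9(Q-Q')+2MQ'+O(1).
\end{equation}

\emph{The estimate.} The range of each $\alpha_j$ is stable under scaling. Hence $q-1$ times our sum is equal to the sum over all $\lambda\in\Fq$ minus the sum for $\lambda=0$. As $\Psi$ is linear in $\alpha$, each of these two sums equals
\[
\frac{q\,\#I(\Fq)-\#Y(\Fq)}{q-1},
\]
where $Y$ is the variety of summation and $I\subset Y$ is the hypersurface $\Psi=0$.

Give weight $1$ to $\lambda$ and $x$, and weight $\delta_a-\delta_j\geq0$ to $\alpha_j$. Then $\Psi$ is homogeneous of degree $\delta_a$. So Lemma~\ref{cones} applies, the base being the product of $P$ and of the $A_j$ of weight zero. The Betti numbers involved are $\ll C^N$ by Katz's bound, because $P$ is a linear space with at most two linear subspaces removed. With \eqref{crit} we obtain
\[
q^{-\dim E'}\Bigl|\sum_{x,\alpha}\psi(\Psi(1,x,\alpha))\Bigr|\ll C^Nq^{-9(Q-Q')/2+MQ'} .
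\]

Average over the cosets, and sum over $P$ and over $\alpha_1,\dots,\alpha_{a-1}$. The contribution of the $\alpha$ under consideration to $\sum_\alpha\mathfrak s(\alpha)$ is
\[
\ll C^Nq^{-Q/2+(M+13/2)Q'}\ll C^Nq^{-Q/4}\ll\bigl(Cq^{-\varepsilon^R/4}\bigr)^N .
\]
This tends to zero if $q>C^{4/\varepsilon^R}$, a bound that depends only on $M$ and $(\delta_a)$. Theorem~\ref{circle} is proved.\qed

\section{Smooth complete intersections}

We now prove the theorems of the introduction. Let $F_1,\dots,F_c$ be forms of degrees $2\le d_a\le p$ on a vector space $V$ of dimension $n+1$, over a field of characteristic $p$. Assume that they define a smooth complete intersection $X$, with affine cone $\widehat X$. Put $\sigma=\sum d_a^2$, so that $c\le\sigma/4$, and assume that $n\ge150\sigma$.

To treat the projective and affine cases together, we let $W$ be either $V$ or a hyperplane that cuts out a smooth section $D$. The differentials $dF_a|_W$ are then independent at every non-zero point of $\widehat X$. At points of $W$ this is the smoothness assumption, and elsewhere it follows from Euler's identity.

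For $y\in\widehat X\setminus\{0\}$ and $e\ge1$, let $Y_e(y)\subset W^e$ be the scheme of the polynomials
\[
x(u)=y+x_1u+\dots+x_eu^e,\qquad x_l\in W,
\]
that satisfy the equations
\[
G_{a,j}=[u^j]\,F_a(x(u))=0\qquad(1\le a\le c,\ 1\le j\le d_ae).
\]
We regard $G_{a,j}$ as a polynomial of degree at most $\min(j,d_a)$ in $x_1,\dots,x_e$.

\subsection{Flexibility}

In this subsection and the next, the ground field is algebraically closed.

\begin{prop}\label{flex}
For $y$ in a dense open subcone of $\widehat X$, the system of leading forms $(G^+_{a,j})$ is flexible for every $e\ge1$. In particular the system $(F_a|_W)$ is flexible.
\end{prop}

\begin{proof}
The last assertion follows from the first by taking $e=1$ and keeping the equations with $j=d_a$.

\medskip
\emph{Step 1: reduction to a grid.} The form $G^+_{a,j}$ is $[u^j]F_a(y+x_1u)$ if $j\le d_a$, and $[u^j]F_a(x(u)-y)$ if $j\ge d_a$. Substitute $\tau^{l^2}x_l$ for $x_l$, divide by the appropriate power of $\tau$ and set $\tau=0$. By convexity, $G^+_{a,j}$ degenerates to
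\[
H_{a,j}=[u^j]\,F_a(x_{l-1}u^{l-1}+x_lu^l),\qquad l=\lceil j/d_a\rceil,\quad x_0=y.
\]
The loci in the definition of flexibility form closed families of cones over the $\tau$-line, so their dimensions can only increase at $\tau=0$. It thus suffices to show that $H$ is flexible.

The chain equations of $H$ have variables $\xi_{i,l}\in W$, indexed by the vertices of the grid $0\le i\le N$, $1\le l\le e$. Explicitly,
\begin{equation}\label{grid}
H_{a,j,m}=[t^mu^j]\,F_a\Bigl(\sum\xi_{i',l'}t^{i'}u^{l'}\Bigr),
\end{equation}
where $i'$ takes two consecutive values and $l'\in\{l-1,l\}$. When $l=1$, the terms with $l'=0$ are replaced by the single term $y$.

For a vertex $\omega=(i,l)$, let $\mathscr C_\omega$ be the set of the equations of $\mathscr C_i$ with $\lceil j/d_a\rceil=l$. It has at most $\sum d_a(2d_a-1)\le2\sigma$ elements. They involve only the vertices of the grid that lie in
\[
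\mathscr N(\omega)=\{i-1,i,i+1\}\times\{l-1,l\}.
\]
Order the vertices with the even columns first, and each column by increasing $l$. Then $\mathscr C_\omega$ involves only $\omega$ and earlier vertices.

Say that $\omega$ is \emph{bad} at $\xi$ if $\partial\mathscr C_\omega/\partial\xi_\omega$ is not surjective. By triangularity,
\begin{equation}\label{badcount}
\df(\xi)\le2\sigma\cdot\#\{\text{bad vertices}\}.
\end{equation}

\emph{Step 2: one vertex.} We claim that, for $y$ in a dense open subcone, the locus where a given vertex $\omega=(i,l)$ is bad has codimension at least $n-2c-2\sigma$.

If $l=1$, treat $y\in V$ as an additional variable for the moment. Then every equation \eqref{grid} is homogeneous of degree $d_a$. Fix a non-trivial linear combination of the equations of $\mathscr C_\omega$, and let $\mathscr Z$ be the locus where its differential in $\xi_\omega$ vanishes. We show that $\mathscr Z$ has codimension at least $n-c$. By passing to the cone at infinity of $\mathscr Z$, we may assume that all the equations occurring in the combination have the same degree. Then $\mathscr Z$ is a cone.

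Intersect $\mathscr Z$ with the linear space of the points $\xi_{i',l'}=\lambda_{i',l'}\eta$ (and $y=\lambda_0\eta$ if $l=1$), where $\eta$ runs over $W$ and the scalars $\lambda$ are to be chosen. On this space the differential of \eqref{grid} in $\xi_\omega$ is $\Pi_{a,j,m}(\lambda)\,dF_a(\eta)|_W$, where
\[
\Pi_{a,j,m}(\lambda)=[t^{m-i}u^{j-l}]\Bigl(\sum\lambda_{i',l'}t^{i'}u^{l'}\Bigr)^{d_a-1},
\]
with the same convention as in \eqref{grid} when $l=1$. By the definition of $\mathscr C_\omega$, the pair $(m-i,j-l)$ is a sum of $d_a-1$ of the exponents $(i',l')$ that occur. Since $d_a-1<p$, no multinomial coefficient vanishes, and so $\Pi_{a,j,m}\ne0$. For fixed $a$, these polynomials have distinct weights when $\lambda_{i',l'}$ is given weight $(i',l')$ and $\lambda_0$ weight $(0,0)$. They are therefore linearly independent.

We can thus choose $\lambda$ so that the intersection is given by $\sum_a\gamma_a\,dF_a(\eta)|_W=0$, with scalars $\gamma_a$ not all zero. This cone meets $\widehat X$ only at the origin, so its dimension is at most $c$. Hence $\mathscr Z$ has codimension at least $\dim W-c\geq n-c$.

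Letting the linear combination vary, we find that $\omega$ is bad in codimension at least $n-c-2\sigma$. This proves the claim for $l\ge2$. For $l=1$, recall that $\widehat X$ has codimension $c$ in $V$. So the fibre of the bad locus over a general $y\in\widehat X$ has codimension at least $n-2c-2\sigma$. Only two conditions on $y$ arise, one for each parity of $i$, and they do not depend on $N$ or $e$.

\medskip
\emph{Step 3: many vertices.} Let $\mathscr I$ be a set of chain equations. Consider the locus where they vanish and where the set of bad vertices is a given set $\mathfrak B$. Some class of $(i,l)$ modulo $(3,2)$ meets $\mathfrak B$ in a subset $\mathfrak B'$ with $|\mathfrak B'|\ge|\mathfrak B|/6$. The sets $\mathscr N(\omega)$, for $\omega\in\mathfrak B'$, are pairwise disjoint. Let $\mathfrak D$ be the union of these sets and of $\mathfrak B$, so that $|\mathfrak D|\le|\mathfrak B|+5|\mathfrak B'|$.

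By triangularity, the morphism
\[
\xi\mapsto\bigl((\xi_\omega)_{\omega\in\mathfrak D},\ (\mathscr C_\omega(\xi))_{\omega\notin\mathfrak D}\bigr)
\]
is smooth along our locus. On the image of the locus, at least $|\mathscr I|-2\sigma|\mathfrak D|$ coordinates of the second group vanish. The coordinates of the first group satisfy the badness conditions at the vertices of $\mathfrak B'$, which bear on disjoint sets of variables. So the codimension of the locus is at least
\[
|\mathscr I|-2\sigma|\mathfrak D|+(n-2c-2\sigma)|\mathfrak B'|\ \ge\ |\mathscr I|+\Bigl(\frac{137}{6}-2\Bigr)\sigma|\mathfrak B|\ \ge\ |\mathscr I|+20\sigma|\mathfrak B| .
\]
In view of \eqref{badcount}, the system $H$ is flexible.
\end{proof}

We call $y$ \emph{general} if it satisfies the two codimension conditions of Step~2. These conditions are open in $y$ and in the coefficients of the $F_a$. In particular a general point of $\widehat X(K)$ has general reduction at almost all places.

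\subsection{Curves through an arbitrary point}

View $x\in Y_e(y)$ as a section of $V\otimes\OO(e)$ on $\PP^1$, and let $\KK_x$ be the kernel of
\[
dF(x)|_W:W\otimes\OO(e)\to\bigoplus_a\OO(d_ae).
\]
This map is onto if $x$ vanishes nowhere. We say that such an $x$ is \emph{free} if $H^1(\KK_x(-1))=0$, and \emph{very free} if $H^1(\KK_x(-2))=0$.

The Jacobian matrix of the $G_{a,j}$ is the map induced by $dF(x)|_W$ on the sections that vanish at $u=0$. Hence a nowhere vanishing $x$ is free if and only if it is a nonsingular zero. If $x(u)$ is free, so is $x(u^m)$ for all $m\geq1$.

When $y\in W$, the nowhere vanishing points of $Y_e(y)$ correspond to the morphisms $f:\PP^1\to X\cap\PP(W)$ of degree $e$ with $f(0)=[y]$. The bundle $\KK_x$ is then an extension of the pulled-back tangent bundle by $\OO$, so freeness has its usual meaning.

\begin{lem}\label{irred}
There is an integer $e_1$, depending only on $n$, such that for all $e\ge e_1$ and all $y\in\widehat X\setminus\{0\}$, the scheme $Y_e(y)$ is integral and its general point is very free.
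\end{lem}

\begin{proof}
Put $\iota=\dim W-\sum d_a\ge3$. Every component of $Y_e(y)$ has dimension at least $\iota e$.

Apply \S\ref{curve} to the polynomials $F_a(y+\cdot)$ on $W$, with $\Gamma=\PP^1$, $L=e\infty$ and $\Delta=0$. Their leading forms $F_a|_W$ are flexible. By Proposition~\ref{global}, the points of $Y_e(y)$ with $\rho\ge e/8$ form a set of dimension at most $\iota e-10e/8+O(1)$. This is at most $\iota e-2$ when $e$ is large in terms of $n$.

Let $x$ be a point with $\rho<e/8$, and let $b$ be the degree of its divisor of zeros. Write $x=hx'$, where $h$ is a section of $\OO(b)$ with $h(0)=1$, and $x'\in Y_{e-b}(y)$ vanishes nowhere. Since $d_a\geq2$, the matrix $dF(x)$ is divisible by $h$. So Lemma~\ref{small} gives $b\le\rho$. As $\KK_{x'}=\KK_x(-b)$, the same lemma with $\deg\Theta=b+2$ shows that $x'$ is very free. The points $x$ with a given $b\ge1$ therefore form a set of dimension at most $\iota(e-b)+b\le\iota e-2$.

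Thus $Y_e(y)$ is a complete intersection of dimension $\iota e$, whose points are very free outside a subset of codimension $2$. It is normal by Serre's criterion. It is connected, because the substitution $u\mapsto\tau u$ contracts it to a point. Hence it is integral.
\end{proof}

\subsection{Curves over local fields}

From now on $X$ and $W$ are defined over $K$, and $W$ is either $V$ or the hyperplane $x_0=0$. When $W=V$, the condition on the hyperplane section is omitted from the definition of a good place.

\begin{lem}\label{localcurves}
There is an integer $e\ge e_1$, depending only on $n$, with the following property when $q$ is large in terms of $n$. Let $v$ be a place and let $y\in\widehat X(K_v)\setminus\{0\}$. Then $Y_e(y)$ has a free $K_v$-point in each of the following cases:
\begin{enumerate}[label=(\roman*)]
\item $v$ is good; the point can then be taken integral if $y$ is integral and primitive;
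\item $y$ lies in $W$, or $[y]$ is close enough to a $K_v$-point of $X\cap\PP(W)$;
\item $y$ is general and $\sum d_a^3\le n$.
\end{enumerate}
\end{lem}

\begin{proof}
By B\'ezout's inequality, the degree of $Y_{e_1}(y)$ is at most some integer $e_2$ that depends only on $n$. We take $e=e_1\cdot e_2!$. Note that rescaling $y$ does not change $Y_e(y)$ up to isomorphism.

\medskip
(i) Take $y$ primitive, with reduction $\overline y$. The free locus of $Y_e(\overline y)$ is geometrically integral by Lemma~\ref{irred}. As the equations and $\overline y$ vary, these loci are fibres of a single morphism of schemes of finite type over $\mathbf Z$. By the Lang--Weil estimate, each has a $k_v$-point when $q$ is large in terms of $n$. Such a point lifts by Hensel's lemma.

\medskip
(ii) Suppose that $y\in W$, and put $X_W=X\cap\PP(W)$. We use the construction of \cite{Kol99}. A general linear section of $Y_{e_1}(y)$ of dimension zero is \'etale and consists of free points. This gives a free morphism $f_1:\PP^1_{K'}\to X_W$ of degree $e_1$ with $f_1(0)=[y]$, over a separable extension $K'/K_v$ of degree $e_0\le e_2$.

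Choose a closed point $\theta\neq0$ of $\PP^1_{K_v}$ with residue field $K'$, and blow up $(\theta,0)$ in $\PP^1\times\A^1$. The fibre over $0\in\A^1$ consists of a handle $\PP^1_{K_v}$ and a tooth $\PP^1_{K'}$. Map the handle to $[y]$, and map the tooth by $f_1$, with the node as origin. Call this morphism $f_0$. The bundle $f_0^*T_{X_W}$, twisted by the ideal of the point $0$ of the handle, has no $H^1$. Indeed, it is a sum of copies of $\OO(-1)$ on the handle, and $H^1(f_1^*T_{X_W}(-1))=0$ on the tooth.

By \cite[Theorem~II.1.7]{Kol96}, the scheme of morphisms from the fibres to $X_W$ that send $0$ to $[y]$ is smooth over $\A^1$ at $f_0$. The implicit function theorem gives nearby $K_v$-points over non-zero parameters. They are free morphisms $\PP^1\to X_W$ of degree $e_0e_1$. Composing with a power of $u$ yields degree $e$.

Finally, the scheme of pairs $(y,x)$ is smooth over $\widehat X\setminus\{0\}$ at free points. So the existence of a free $K_v$-point is an open condition on $[y]$.

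\medskip
(iii) The equations of $Y_1(y)$ are those attached to a vertex $(i,1)$ with $i$ even. As $y$ is general, their Jacobian matrix drops rank on a cone of codimension at least $n-2c-2\sigma$ in $W$. Choose a $K_v$-subspace of $W$ of dimension $n-3\sigma$ that meets this cone, and the line spanned by $y$, only at the origin. The sum of the squares of the degrees of the equations is
\[
\sum_a\sum_{j\le d_a}j^2\le\tfrac58\sum_ad_a^3<n-3\sigma .
\]
By the $C_2$ property, they have a non-zero solution $x_1$ in this subspace. Then $y+x_1u$ is free, and so is $y+x_1u^e$.
\end{proof}

\subsection{Weak approximation for curves}

Fix this value of $e$. Choose $q_0(n)$ so that Lemma~\ref{localcurves} holds, and so that Theorem~\ref{circle} applies to the equations of $Y_e(y)$ and to those of $X\setminus D\subset\A^n$. For given $n$, only finitely many numbers of variables and sequences of degrees are involved. We assume from now on that $q\ge q_0(n)$.

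\begin{prop}\label{points}
The variety $X$ has a $K$-point and satisfies weak approximation. If $D$ is a smooth hyperplane section and $\infty$ is any place, then $X\setminus D$ satisfies strong approximation off $\{\infty\}$. The approximating points can moreover be taken arbitrarily close, in $X(K_\infty)$, to a given point of $D(K_\infty)$.
\end{prop}

\begin{proof}
By the $C_2$ property, $D$ has points over every $K_v$. So does $X\setminus D$, since $X$ is smooth. By Lang--Weil and Hensel's lemma, $X\setminus D$ has integral points at almost all places.

The leading forms of the affine equations of $X\setminus D$ are the equations of $D$. They have flexible reduction at all good places, by Proposition~\ref{flex}. The assertions on $X\setminus D$ now follow from Theorem~\ref{circle}, because $[1:x]=[\pi_\infty^\nu:\pi_\infty^\nu x]$.

A smooth hyperplane section exists by Bertini's theorem, and $\infty$ may be chosen outside any given finite set. This gives the first assertion.
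\end{proof}

\begin{prop}\label{wacurves}
Let $y\in\widehat X(K)$ be general, and suppose that $Y_e(y)$ has a free point over every $K_v$. Then the free locus of $Y_e(y)$ has a $K$-point and satisfies weak approximation.
\end{prop}

\begin{proof}
By Proposition~\ref{flex}, the leading forms $G^+_{a,j}$ have flexible reduction at almost all places. Flexibility for $N=0$ says that each such reduction defines a complete intersection cone whose singular locus has codimension at least $10$. By Lemma~\ref{cones} and Hensel's lemma, $G^+$ therefore has a nonsingular zero over $K_v$ for almost all $v$.

Choose such a place $\infty$, outside the finite set at which we wish to approximate. By Lemma~\ref{localcurves}(i), the system $G$ has an integral nonsingular zero at almost all places. Theorem~\ref{circle} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thcurves}]
Take $W=V$, and let $X^\circ$ be the set of general points. The local hypothesis of Proposition~\ref{wacurves} holds by Lemma~\ref{localcurves}(ii).
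\end{proof}

\subsection{Purity}

\begin{proof}[Proof of Theorems~\ref{thproj} and~\ref{thaff}]
In the projective case put $U=X$, $W=V$, $\mathbf B=\PP^1$ and $S=\emptyset$. In the affine case put $U=X\setminus D$ and $\mathbf B=\A^1$, and let $W$ be the hyperplane of $D$.

Let $Z\subset U$ be closed of codimension at least $2$. Let $\mathscr U$ be the closure of $X$ in $\PP^n_\Gamma$, with the closures of $Z$ and of $X\setminus U$ removed. We must find a $K$-point in any non-empty set of the form
\[
\prod_{v\in T\setminus S}\mathscr V_v\times\prod_{v\notin T}\mathscr U(\OO_v),
\]
where $T\supset S$ is finite and each $\mathscr V_v$ is open in $(U\setminus Z)(K_v)$. We may enlarge $T$ freely.

We shall use the following remark twice. For $[y]\in U$, the evaluation map
\begin{equation}\label{evmap}
(\mathbf B\setminus\{0\})\times\{x\in Y_e(y)\text{ very free}\}\to U,\qquad(u,x)\mapsto[x(u)]
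\end{equation}
is smooth. Indeed, $H^1(\KK_x(-2))=0$, so the sections of $\KK_x$ that vanish at $0$ generate it at every other point.

Enlarge $T$ so that $T\neq S$ and all places outside $T$ are good. Let $v\notin T$, and let $[\overline y]$ be a $k_v$-point of the reduction of $U$. By Lemma~\ref{irred} and the remark, the free $x\in Y_e(\overline y)$ with $[x(1)]\in\mathscr U$ form a non-empty geometrically integral variety. As $v$ and $\overline y$ vary, these varieties are fibres of a single morphism of finite type. After enlarging $T$ again, the Lang--Weil estimate and Hensel's lemma give:
\begin{itemize}
\item[$(*)$] if $v\notin T$ and $[y]\in U(K_v)$ reduces to a point of the reduction of $U$, then there is a free $x\in Y_e(y)(K_v)$ with $[x(1)]\in\mathscr U(\OO_v)$.
\end{itemize}
The subset $Z$ has influenced $T$ here, but neither $e$ nor $q_0(n)$.

\medskip
\emph{Choice of a point.} By Proposition~\ref{points}, there is $[y]\in U(K)$ lying in $\mathscr V_v$ for all $v\in T\setminus S$. After shrinking one $\mathscr V_v$, we may assume that $y$ is general. In the affine case, we take $[y]$ integral on $X\setminus D$ outside $T$, and close to a point of $D(K_v)$ at each $v\in S$.

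Then $Y_e(y)$ has a free point over every $K_v$, by Lemma~\ref{localcurves}. In the projective case this is (ii). In the affine case it is (ii) at the places of $S$, and (i) or (iii) at the others.

Let $T'$ be the finite set of places $v\notin T$ at which $[y]\notin\mathscr U(\OO_v)$.

\medskip
\emph{Choice of a curve.} Since \eqref{evmap} is smooth, the inverse image of $Z$ has codimension at least $2$, and so does not dominate $Y_e(y)$. As $[y]\notin Z$, the curves in a dense open subset of $Y_e(y)$ map $\mathbf B$ into $U\setminus Z$. This open subset has free points over every $K_v$, because $Y_e(y)$ is integral and has smooth points there.

Apply Proposition~\ref{wacurves}. At the places of $T'$ we approximate the local curves given by $(*)$, and at one place of $T$ we approximate a point of this open subset. We obtain a $K$-morphism
\[
f:\mathbf B\to U\setminus Z,\qquad f(0)=[y],\qquad f(1)\in\mathscr U(\OO_v)\ \text{ for all }v\in T' .
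\]

\emph{Choice of a parameter.} Let $T''$ be the finite set of places $v\notin T\cup T'$ at which $f$ does not extend to a morphism $\mathbf B_{\OO_v}\to\mathscr U$. The curve $\mathbf B$ satisfies strong approximation off $S$. So there is $u\in\mathbf B(K)$ which is close to $0$ at the places of $(T\setminus S)\cup T''$, close to $1$ at the places of $T'$, and in $\mathbf B(\OO_v)$ at all other places outside $S$.

For $v\in T\setminus S$, the point $f(u)$ is close to $[y]$, and so lies in $\mathscr V_v$. For $v\in T''$ it is close to $[y]\in\mathscr U(\OO_v)$, and for $v\in T'$ it is close to $f(1)\in\mathscr U(\OO_v)$. At the remaining places outside $S$ it lies in $\mathscr U(\OO_v)$ because $f$ extends. Thus $f(u)$ is the required point.
\end{proof}

\end{document}
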